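# Real quadratic fields with regulator beyond (log d)³

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1971 Yamamoto constructed infinitely many real quadratic fields with regulator $\gg(\log d)^3$, where $d$ is the discriminant. We prove unconditionally that infinitely many have regulator larger than $(\log d)^{3+1/600}$. We also show that $\gg\sqrt x$ fields with $d\le x$ have regulator at least $(\log d)^{5/2-o(1)}$, where the previous exponent was 2. We deduce results on periods of continued fractions and on class numbers.

## 1. Introduction

Let $T(d)$ be the period length of the continued fraction of $\sqrt d$. Battistoni, Grenié and Molteni [BGM] bound the moments of $T(d)$ from above. Their computations suggest that its mean size is $\sqrt d$, up to a power of $\log d$.

Lower bounds are much harder. Long periods are easy to produce if $d$ may have a large square factor, as with $d=5^{2k+1}$. For squarefree $d$ we have $T(d)\ll R\ll T(d)\log d$, where $R$ is the regulator of $\mathbb Q(\sqrt d)$. So the problem is to find *fields* with large regulator. The same problem stands in the way of Gauss's conjecture that infinitely many real quadratic fields have class number $h=1$.

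Write $d$ for the field discriminant. The best previous results are as follows.

* **Infinitely many fields.** Yamamoto [Ya] proved $R\gg(\log d)^3$ for the fields $\mathbb Q\big(\sqrt{(p^kq+p+1)^2-4p}\big)$, and Reiter [Re] made this explicit. Halter-Koch claimed the exponent 4, but his proof is invalid; see Bernardini [Be, §1]. To my knowledge, 3 has remained the record.
* **About $\sqrt x$ fields with $d\le x$.** Yamamoto proved $R\gg(\log d)^2$ for $d=m^2\pm4p$. Bernardini [Be] used this to find $x^{1/2-\varepsilon}$ fields with $h\ll \sqrt d/((\log d)^2\log\log d)$.
* **Almost all fields.** Diao [Di] recently proved $R\gg(\log d)^{3/2}/\sqrt{\log\log d}$.

We improve the first two exponents.

**Theorem 1.** For $k\ge2$ let $D_k=(2\cdot6^k-7)^2-24$. Let $d_k$ and $R_k$ be the discriminant and the regulator of the field $\mathbb Q(\sqrt{D_k})$. Then $d_k\to\infty$, and
$$R_k>(\log d_k)^{3+1/600}$$
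for all but $O(N^{39/40})$ of the integers $k\le N$.

**Theorem 2.** For all but $O(X/\sqrt{\log X})$ of the integers $5\le m\le X$ such that $d=m^2-8$ is squarefree, the regulator of $\mathbb Q(\sqrt d)$ satisfies
$$R\gg\frac{(\log d)^{5/2}}{\log\log d}.$$

**Corollary 3.**

(a) Infinitely many squarefree $d$ satisfy $T(d)\gg(\log d)^{2+1/600}$.

(b) There are $\gg\sqrt x$ real quadratic fields with $d\le x$ and $h\ll\sqrt d\,(\log\log d)^2/(\log d)^{5/2}$.

(c) Assume the quasi-Riemann hypothesis for Dirichlet $L$-functions, of which a proof is announced in [OA]. Then infinitely many real quadratic fields satisfy $h\ll\sqrt d\,\log\log d/(\log d)^{3+1/600}$.

Only (c) depends on [OA]. The constant $1/600$ is not optimized. All these bounds remain far from the conjectured typical size $R=d^{1/2+o(1)}$.

**Method.** Yamamoto's bound can be read as follows: a certain lattice of $S$-units has rank 3 and covolume $\asymp R$, and its nonzero vectors have length $\gg\log d$. Suppose that this bound is nearly sharp for many $k$. We construct one algebraic curve through $S$-units taken from many different fields (§4). We then show that no such curve exists (§5).

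The construction needs $\log d_k$ to be not much smaller than $\log D_k$. No such bound is known for squarefree parts of exponential sequences. In §3 we derive it from the assumption that the regulator is small.

Auxiliary polynomials on short real intervals were applied to Pell's equation by Reuss and by Diao [Di], following Heath-Brown. Our constructions are 2-adic. Section 3 is in the spirit of Bombieri's global relations between $G$-functions, and it uses the function field arguments of Mason and of Brownawell and Masser. Section 5 adapts Dörge's proof of Hilbert's irreducibility theorem.

All implied constants are absolute. A prime $'$ denotes conjugation. The *size* of an integer polynomial or matrix is the logarithm of the largest absolute value of its coefficients.

## 2. A lattice of S-units

Fix a large $k$ and omit it from the notation. Put
$$C=2\cdot6^k,\qquad K=\mathbb Q(\sqrt D)\subset\mathbb R,\qquad \Delta=\log d,\qquad \eta=\tfrac12(C-7+\sqrt D).$$
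Then
$$\eta+\eta'=C-7,\qquad \eta\eta'=6,\qquad(1+\eta)(1+\eta')=C.$$
The number $D$ is a nonsquare congruent to $1 \bmod 24$. Hence 2 and 3 split in $K$, and $d\ge73$. Since $1+\eta'\equiv-\eta \pmod 6$, there are primes $\mathfrak p\mid2$ and $\mathfrak q\mid3$ with
$$(\eta)=\mathfrak p\mathfrak q,\qquad(1+\eta')=\mathfrak p^{k+1}\mathfrak q^k.$$

Let $\mathcal O=\mathcal O_K[1/6]$, and let $S$ consist of the six places above $\infty,2,3$. For $0\ne\beta\in\mathcal O$, the product $\mathcal N(\beta)=\prod_{v\in S}|\beta|_v$ equals $\#(\mathcal O/\beta)$. Therefore
$$0\ne\beta\in(\sqrt d)^j\mathcal O\quad\Longrightarrow\quad\mathcal N(\beta)\ge d^j.\tag{1}$$

The vectors $(1,1)$ and $(k+1,k)$ generate $\mathbb Z^2$. So $\mathcal O^\times$ is generated by $-1,2,3,\eta,1+\eta'$ and the fundamental unit $\epsilon$. The group $\Gamma=\{\alpha/\alpha':\alpha\in\mathcal O^\times\}$ is thus generated by
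$$\xi_1=\frac{\eta}{\eta'}=\frac{\eta^2}6,\qquad \xi_2=\frac{1+\eta}{1+\eta'}=\frac{\eta(\eta+1)}{\eta+6},\qquad \xi_3=\frac{\epsilon}{\epsilon'}.\tag{2}$$
Put $\Gamma_0=\langle\xi_1,\xi_2\rangle$. For $\gamma\in\Gamma$ let
$$\lambda(\gamma)=(\log|\gamma|,\ \log|\gamma|_{\mathfrak p},\ \log|\gamma|_{\mathfrak q}),$$
and let $\|\gamma\|$ be the $\ell^1$ norm of $\lambda(\gamma)$. Since $\gamma\gamma'=1$, we have $\prod_{v\in S}\max(1,|\gamma|_v)=e^{\|\gamma\|}$. Also
$$\begin{aligned}\lambda(\xi_1)&=(2k\log6+O(1),\ -\log2,\ -\log3),\\ \lambda(\xi_2)&=(k\log6+O(1),\ (k+1)\log2,\ k\log3),\\ \lambda(\xi_3)&=(2R,\ 0,\ 0).\end{aligned}\tag{3}$$
So $\xi_1,\xi_2,\xi_3$ is a basis of $\Gamma$, and $\lambda(\Gamma)$ is a lattice of covolume $2R\log2\log3$.

**Lemma 4.**

(i) Every $\gamma\in\Gamma$ satisfies $\gamma\equiv1 \pmod{\sqrt d\,\mathcal O}$. If $\gamma\neq1$, then $\|\gamma\|\ge\Delta/2$.

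(ii) If $1\ne\gamma\in\Gamma_0$, then $\max(|\log|\gamma||,\ |\log|\gamma|_{\mathfrak q}|)\gg k$.

(iii) $\Gamma$ has a basis $\gamma_1,\gamma_2,\gamma_3$ with $\prod\|\gamma_i\|\ll R$. In this basis, $\xi_1$ and $\xi_2$ have exponent vectors $\mathbf a_1,\mathbf a_2$ of length $O(k)$.

(iv) $R\gg k/\log k$. In particular, $d_k\to\infty$.

*Proof.* (i) We have $\alpha-\alpha'\in\sqrt d\,\mathcal O$ for all $\alpha\in\mathcal O$, which gives the congruence. For $\gamma\ne1$, (1) then gives $d\le\mathcal N(\gamma-1)\le4e^{\|\gamma\|}$.

(ii) By (3), the first and third coordinates of $\lambda(\xi_1)$ and $\lambda(\xi_2)$ form a matrix $kM_0+O(1)$, where $M_0$ is fixed and invertible.

(iii) This follows from Minkowski's second theorem and Cramer's rule.

(iv) We use the following case of the theorem of Baker and Wüstholz [BW]. Let $\alpha_1,\dots,\alpha_5$ be positive elements of a real quadratic field, with logarithmic Weil heights $h_i\ge1/2$. Let $\Lambda=\sum n_i\log\alpha_i\neq0$, with integers $|n_i|\le B$ and $B\ge3$. Then $-\log|\Lambda|\ll h_1\cdots h_5\log B$.

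Apply this to $\Lambda=\log(6\xi_1/C^2)=2\log(\eta/C)$, which is nonzero and $O(1/C)$. It is a linear form in the logarithms of $2,3,|\gamma_1|,|\gamma_2|,|\gamma_3|$ with coefficients $O(k)$. The height of $\gamma_i$ is $\|\gamma_i\|/2$. Hence $k\ll R\log k$. ∎

In §§3–5, $N$ is a large integer and
$$A=\lceil N^{1/600}\rceil .$$
Call $k\in[N,2N)$ **bad** if $R_k\le\Delta_k^{3+1/600}$. To prove Theorem 1 it suffices to show that there are $O(N^{39/40})$ bad $k$. By Lemma 4 and the inequality $d\le D$, every bad $k$ satisfies
$$R\ll A\Delta^3,\qquad \|\gamma_i\|\ll A\Delta,\qquad N^{1/4}\le\Delta\ll N.\tag{4}$$

## 3. A small regulator forces a large discriminant

**Proposition 5.** If $k$ is bad, then $N\ll A^7\Delta$.

*Proof.* Suppose that $N/(A^7\Delta)$ exceeds a sufficiently large absolute constant. We derive a contradiction.

Put
$$\mathcal R=\mathbb Z[X_1^{\pm1},X_2^{\pm1},X_3^{\pm1}],\qquad \mathfrak m=(X_1-1,X_2-1,X_3-1),\qquad P=(\gamma_1,\gamma_2,\gamma_3).$$
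By Lemma 4(i), evaluation at $P$ maps $\mathfrak m^j$ into $(\sqrt d)^j\mathcal O$.

The group $\mathcal R/\mathfrak m^j$ is free on the monomials in the $X_i-1$ of degree less than $j$. In this basis the coordinates of $X^{\mathbf b}$ are products of binomial coefficients. They have size $O(j\log N)$ when $j,|\mathbf b|\ll N$.

Let
$$u=X^{\mathbf a_1},\qquad v=X^{\mathbf a_2},\qquad\Phi=u(v-1)^2-6(u-v)^2.$$
Then $\Phi$ has five monomials, and $\Phi(P)=0$ by (2). The functions $u,v$ are part of a coordinate system on the torus. So $\Phi$ vanishes to order exactly 2 at $\mathbf 1=(1,1,1)$, and $\mathcal R/((\Phi)+\mathfrak m^j)$ has rank $\binom{j+2}3-\binom j3=j^2$.

**Step 1: a polynomial of low degree vanishing at $P$.** Let $r=c_1A$, where $c_1$ is a large absolute integer, and let
$$\mathcal B=\{\mathbf b\in\mathbb Z^3:\ 0\le b_i\le r\Delta/(6\|\gamma_i\|)\}.$$
The monomials $X^{\mathbf b}$ with $\mathbf b\in\mathcal B$ have degree at most $r$. Their number is $\gg r^3\Delta^3/R\gg r^3/A$, which exceeds $4r^2$ when $c_1$ is large. So some nonzero integer combination $F$ of them lies in $(\Phi)+\mathfrak m^{2r}$.

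The congruence $F\equiv\Phi E \pmod{\mathfrak m^{2r}}$ is a system of $O(r^3)$ homogeneous linear equations in the coefficients of $F$ and $E$. Its matrix has size $O(r\log N)$. By Cramer's rule, the solution space is spanned by integer vectors of size $O(r^4\log N)$. We may therefore take $F\neq0$ of that size.

Define a derivation by $\partial X^{\mathbf b}=\det(\mathbf a_1,\mathbf a_2,\mathbf b)X^{\mathbf b}$. Since $\partial\Phi=0$, we have $\partial^iF\in(\Phi)+\mathfrak m^r$ for $0\le i\le r$. On the other hand, (4) gives
$$\mathcal N(\partial^iF(P))\le\exp\big(r\Delta/2+O(r^4\log N)\big)<d^r.$$
By (1), $\partial^iF(P)=0$ for $0\le i\le r$.

**Step 2: a second polynomial.** Let $H$ be an irreducible factor of $F$ over $\mathbb C$ that is not a monomial. Let $j\le r$ be its multiplicity. We claim that $H\nmid\partial^jF$.

We have $\partial^jF\equiv j!\,(\partial H)^jF/H^j \pmod H$. So $H\mid\partial^jF$ would imply $H\mid\partial H$, and then $\partial H$ would be a constant multiple of $H$. The difference $\mathbf b\neq0$ of two exponents of $H$ would then satisfy $\det(\mathbf a_1,\mathbf a_2,\mathbf b)=0$. It would give an element $\gamma\ne1$ of $\Gamma_0$ with $\|\gamma\|\le r\Delta/2$. This contradicts Lemma 4(ii), and the claim follows.

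Thus each such $H$ divides $F_2=\sum_{i=0}^rt^i\partial^iF$ for at most $r$ values of $t$. Choose an integer $0\le t\le r^2$ for which $F$ and $F_2$ have no common factor other than monomials. Then $F_2(P)=0$, and $F_2$ has degree at most $r$ and size $O(r^4\log N)$.

In $(\mathbb C^\times)^3$, the equations $F=F_2=0$ define a union of irreducible curves $Z$, with degrees $\delta_Z$ and multiplicities $m_Z$. Bézout's theorem gives $\sum m_Z\delta_Z\le r^2$.

Let $\tilde Z$ be the smooth projective model of $Z$, and let $g$ be its genus. Let $\Sigma\subset\tilde Z$ be the set of zeros and poles of the $X_i$. Since $g\le\delta_Z^2$ and $\#\Sigma\le6\delta_Z$,
$$\chi:=2g-2+\#\Sigma\ll\delta_Z^2.$$
For $z\in\tilde Z$ put $\mathbf o_z=(\operatorname{ord}_zX_i)_{i\le3}$. Its entries have absolute value at most $r^2$.

**Step 3: $\Phi$ does not vanish identically on any $Z$.** Suppose that it vanishes on $Z$.

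First assume that $u$ and $v$ are both constant on $Z$. Choose $z$ with $\mathbf o_z\ne0$. The vectors $\mathbf a_1,\mathbf a_2$ are orthogonal to $\mathbf o_z$ and are part of a basis of $\mathbb Z^3$. So they generate $\mathbf o_z^\perp\cap\mathbb Z^3$. This lattice contains a nonzero vector of length $O(r^2)$. Lemma 4(ii) and (4) give $N\ll r^2A\Delta$, a contradiction.

Otherwise $y=6(u-v)/(v-1)$ is a nonconstant function on $\tilde Z$, with
$$u=y^2/6,\qquad v=y(y+1)/(y+6).$$
Hence $y^{-1}\{0,-1,\infty\}\subset\Sigma$. The Riemann–Hurwitz formula gives $\deg y\le\chi\ll r^4$.

Let $\mathbf o_1$ be the vector attached to a pole of $y$, and $\mathbf o_2$ the vector attached to a zero of $y+1$. They are independent, because $\mathbf o_1\cdot\mathbf a_1\ne0$, $\mathbf o_2\cdot\mathbf a_1=0$ and $\mathbf o_2\neq0$. Also $|\mathbf o_i\cdot\mathbf a_j|\le2\deg y$. Therefore
$$(\mathbf o_1\times\mathbf o_2)\times\mathbf a_j=(\mathbf o_1\cdot\mathbf a_j)\mathbf o_2-(\mathbf o_2\cdot\mathbf a_j)\mathbf o_1=O(r^6).$$
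Since $\mathbf o_1\times\mathbf o_2$ is a nonzero integer vector, $\mathbf a_1$ and $\mathbf a_2$ lie within $O(r^6)$ of the line it spans. By (4), $\lambda(\xi_1)$ and $\lambda(\xi_2)$ lie within $O(r^6A\Delta)$ of a single line through the origin. By (3), this forces $N\ll r^6A\Delta\ll A^7\Delta$, again a contradiction.

**Step 4: a multiplicity bound.** On $Z$, write $\Phi$ as a nonzero combination of $s\le5$ monomials $f_1,\dots,f_s$ that are linearly independent on $Z$. Their Wronskian, divided by $f_1\cdots f_s$, is a nonzero meromorphic $\binom s2$-fold differential on $\tilde Z$. Its poles lie in $\Sigma$ and have order at most $\binom s2$. So it has at most $\binom s2\chi$ zeros outside $\Sigma$.

At a point $z\notin\Sigma$, this differential has order at least $\operatorname{ord}_z\Phi-(s-1)$. At most $\delta_Z$ points of $\tilde Z$ lie over $\mathbf 1$, and none of them is in $\Sigma$. Hence
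$$\sum_{z\mapsto\mathbf 1}\operatorname{ord}_z\Phi\le10\chi+4\delta_Z\ll\delta_Z^2.$$

Let $\nu$ be the colength of $(F,F_2,\Phi)$ in the local ring of $(\mathbb C^\times)^3$ at $\mathbf 1$. The scheme $F=F_2=0$ is a complete intersection, so it has no embedded points. By Step 3 and the standard length formula [Fu, Lemma A.2.7 and Example 1.2.3],
$$\nu=\sum_Zm_Z\sum_{z\mapsto\mathbf 1}\operatorname{ord}_z\Phi\ll r^4.$$

**Step 5: conclusion.** By the definition of $\nu$, we have $\mathfrak m^\nu\subset(F,F_2,\Phi)+\mathfrak m^{\nu+1}$ over $\mathbb C$, and hence over $\mathbb Q$.

The image of $(F,F_2,\Phi)$ in $\mathcal R/\mathfrak m^{\nu+1}$ is spanned by the columns of an integer matrix with $O(r^{12})$ rows and size $O(r^4\log N)$. Let $Q$ be a nonzero minor of the largest possible order. Then $\log|Q|\ll r^{16}\log N$, and Cramer's rule gives
$$Q\,\mathfrak m^\nu\subset(F,F_2,\Phi)+\mathfrak m^{\nu+1}\quad\text{in }\mathcal R.$$

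Now evaluate at $P$. The nonzero ideal $\mathfrak a=(\gamma_1-1,\gamma_2-1,\gamma_3-1)$ of the Dedekind ring $\mathcal O$ satisfies $Q\mathfrak a^\nu\subset\mathfrak a^{\nu+1}$. So $Q\in\mathfrak a\subset\sqrt d\,\mathcal O$. By (1), $\Delta\le2\log|Q|\ll A^{16}\log N$. This contradicts $\Delta\ge N^{1/4}$. ∎

## 4. One curve through many fields

For each bad $k$, let $\mu$ be the power of 2 with
$$N\log N\le\mu\Delta_k<2N\log N.\tag{5}$$
By (4) and Proposition 5, $\log N\ll\mu\ll A^7\log N$. Put
$$J=\mu^2,\qquad\rho=N/J.$$
Then $2J\le A^{15}$ and $1\le\rho=o(N)$. Moreover,
$$R_k/\rho^3\ll A\mu^3(\log N)^3=o(A^{23}).$$
Apply Minkowski's first theorem, and invert the resulting element if necessary. We obtain $1\ne\theta_k\in\Gamma$ with
$$|\log|\theta_k||\le\rho,\qquad|\log|\theta_k|_{\mathfrak q}|\le\rho,\qquad0\le e_k:=-\operatorname{ord}_{\mathfrak p}\theta_k\le A^{23}\rho.\tag{6}$$
Since $\rho=o(N)$, Lemma 4(ii) shows that
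$$\theta_k\notin\Gamma_0.\tag{7}$$

Let $\tau$ be the largest multiple of $\lfloor\rho\rfloor$ not exceeding $e_k$. Thus $0\le e_k-\tau\le\rho$ and $J\tau\le A^{23}N$. Call $(\mu,\tau)$ the *type* of $k$. There are $O(A^{23}\log N)$ types.

Set
$$n=A^{46},\qquad I=A^{554},\qquad H=A^{623},$$
so that $nI\asymp N$ and $H\asymp A^{23}N$. Fix a type and an integer $k_0\in[N,2N)$. Let $\mathcal K$ be the set of bad $k\in[k_0,k_0+I)$ of this type. Write
$$C_0=2\cdot6^{k_0},\qquad x_k=6^{k-k_0},\qquad D(x)=(C_0x-7)^2-24.$$
Then $D(x_k)=D_k$.

**Proposition 6.** There is a nonzero $G\in\mathbb Z[x,Y]$ of size $O(H)$, with $\deg_xG\le2n$ and $\deg_YG\le2J$, such that $G(x_k,\theta_k)=0$ for all $k\in\mathcal K$.

*Proof.* By Hensel's lemma, there is $\phi\in\mathbb Z_2[[z]]$ with $\phi^2-(z-7)\phi+6=0$ and $\phi(0)=-6$. In the completion $K_{\mathfrak p}=\mathbb Q_2$ we have $\eta_k=\phi(C_0x_k)$.

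Let $c_2$ be a large absolute constant. We seek polynomials $U_j,V_j\in\mathbb Z[x]$ for $0\le j\le J$, not all zero. They are to have degree less than $n$ and coefficients at most $2^{j\tau}e^{c_2N}$ in absolute value, and to satisfy two conditions:

(a) $U_j(x)+V_j(x)\phi(C_0x)\equiv0\pmod{2^{2j\tau}}$ in $\mathbb Z_2[[x]]$, for each $j$.

(b) $U=\sum_j2^{-j\tau}U_jY^j$ and $V=\sum_j2^{-j\tau}V_jY^j$ lie in the ideal $(D(x)^\mu,(Y-1)^{2\mu})$ of $\mathbb Z[1/6][x,Y]$.

We use the pigeonhole principle. The number of tuples with coefficients in $[0,2^{j\tau}e^{c_2N}]$ exceeds
$$e^{2c_2nN(J+1)}\prod_j2^{2nj\tau}.\tag{8}$$

Since $2^N\mid C_0$, the series $\phi(C_0x)$ reduces modulo $2^{2j\tau}$ to a polynomial of degree at most $2A^{23}$. So the left side of (a) takes at most
$$2^{2j\tau(n+2A^{23})}\le2^{2nj\tau}\,2^{4nN}$$
values.

For (b), put $z=C_0x$. Then $D=z^2-14z+25$ is monic in $z$. Express the remainders of $U$ and $V$ in the basis $z^a(Y-1)^b$, with $0\le a,b<2\mu$. This gives $8J$ coordinates. Each has denominator dividing $2^{J\tau}C_0^n$ and absolute value at most $n(J+1)\,2^J40^{\mu n}e^{c_2N}$. So each takes at most $e^{c_2N+O(nN)}$ values.

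The total number of pigeonholes is therefore at most
$$e^{8c_2NJ+O(nNJ)}\prod_j2^{2nj\tau},$$
with an implied constant independent of $c_2$. For large $c_2$ this is less than (8). The difference of two tuples in the same pigeonhole satisfies (a) and (b).

Now let $k\in\mathcal K$, and put $\beta=U(x_k,\theta_k)+\eta_kV(x_k,\theta_k)$. Both $D_k$ and $(\theta_k-1)^2$ lie in $d_k\mathcal O$. So $\beta\in d_k^\mu\mathcal O$ by (b).

The number $\beta$ is the sum of the terms
$$2^{-j\tau}\big(U_j(x_k)+\eta_kV_j(x_k)\big)\theta_k^{\,j}.$$
We bound each term at the places of $S$, using (6).

* At each real place it is at most $ne^{c_2N}6^{nI}(1+\eta_k)e^{J\rho}=e^{O(N)}$.
* At $\mathfrak q$ and $\mathfrak q'$ it is at most $e^{J\rho}=e^N$.
* At $\mathfrak p$, by (a), its order is at least $j\tau-je_k\ge-N$.
* At $\mathfrak p'$ its order is at least $je_k-j\tau\ge0$.

Hence $\mathcal N(\beta)\le e^{O(N)}$. By (5), $d_k^{2\mu}\ge e^{2N\log N}$. So (1) gives $\beta=0$.

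Take $G=4^{J\tau}\big(U^2+(C_0x-7)UV+6V^2\big)$. Its value at $(x_k,\theta_k)$ is a multiple of $\beta$, so it vanishes there. It is nonzero because $D(x)$ is not a square in $\mathbb Q(x,Y)$. ∎

## 5. The curve contains few of the points

**Proposition 7.** $\#\mathcal K\ll I/A^{40}$.

*Proof.* Put
$$W=A^{453},\qquad B=A^{256},\qquad M=A^{186}.$$
Let $a(x)$ and $b(x)$ be the highest and lowest nonzero coefficients of $G$ as a polynomial in $Y$. Let $G_0$ be the product of the distinct irreducible factors of $G$ that involve $Y$. Let $\mathcal E\subset\mathbb C$ consist of the zeros of $a$, of $b$, of $D$, and of the $Y$-discriminant of $G_0$. Then $\#\mathcal E\ll nJ\ll A^{61}$.

Divide $[k_0,k_0+I)$ into blocks of length $B$. Call the block starting at $k_1$ *regular* if no nonzero $x\in\mathcal E$ satisfies $|\log_6|x/x_{k_1}||\le3W$. The irregular blocks contain $O(A^{61}W)=O(I/A^{40})$ integers in total.

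We show that a regular block contains at most $10MA^{30}=10B/A^{40}$ elements of $\mathcal K$. This will prove the proposition.

**Step 1: analytic branches.** Work on the annulus $|\log_6|x/x_{k_1}||<2W$. There $|\log|x||\ll I$, and $|x-c|\ge|x|/2$ for every $c\in\mathcal E$. So $|a(x)|,|b(x)|\ge e^{-O(N)}$. By Cauchy's bound, every nonzero root $Y$ of $G(x,\cdot)$ satisfies $|Y|^{\pm1}\le e^{O(H)}$. Since $|C_0x|$ is large, $\sqrt{D(x)}$ has a single-valued branch on the annulus that is positive for $x>0$.

The nonzero roots form an unramified cover of the annulus, of degree at most $2J$. So they are given by at most $2J$ holomorphic functions of $\log x$. Each has a period $2\pi is$, for some integer $1\le s\le2J$.

For $k\in\mathcal K$ in the block, $\theta_k$ is the value of one of these functions at the real number $\log x_k$. Sort these $k$ by that function and by $k\bmod s$. There are at most $A^{30}$ classes. Suppose that some class $\mathcal K'$ has at least $10M$ elements, and let $k_2$ be its least element.

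Substitute $x=x_{k_2}y^s$. The elements $k\in\mathcal K'$ correspond to distinct integers
$$y_k=6^{(k-k_2)/s}\in[1,6^{B/s}].$$
The branch becomes a holomorphic function $Y(y)$ on $|\log_6|y||\le W/s$, with $Y(y_k)=\theta_k$. Put
$$t=Y+Y^{-1},\qquad w=(Y-Y^{-1})\sqrt{D(x_{k_2}y^s)}.$$
Both functions are bounded by $e^{O(H)}$ on this annulus. Their values at $y_k$ are the traces of $\theta_k$ and of $\theta_k\sqrt{D_k}$. By (6), these values lie in $6^{-H}\mathbb Z$.

**Step 2: the values come from Laurent polynomials.** Let $f=\sum_jf_jy^j$ be $t$ or $w$. Cauchy's inequality gives $|f_j|\le e^{O(H)}6^{-|j|W/s}$. So at each $y_k$, the terms with $|j|>M$ contribute at most $e^{O(H)}6^{-MW/(2s)}$.

Take any $2M+2$ elements of $\mathcal K'$, and form the determinant with rows
$$(y_k^{-M},\dots,y_k^M,\ f(y_k)).$$
Multiplied by $6^H\prod y_k^M$, it is an integer. Column operations remove the terms with $|j|\le M$ from the last column. So this integer has absolute value at most
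$$\exp\big(O(H+M^2B/s)\big)\,6^{-MW/(2s)}.$$
This is less than 1, because $MW/s\ge AH$ and $W=A^{11}MB$. Hence all these determinants vanish.

The first $2M+1$ columns are independent, by Vandermonde's formula. So there are $\tilde t,\tilde w\in\mathbb Q[y^{\pm1}]$, with exponents in $[-M,M]$, that agree with $t$ and $w$ at $y_k$ for every $k\in\mathcal K'$. The relation
$$\tilde w^2=D(x_{k_2}y^s)\,(\tilde t^{\,2}-4)$$
holds at more than $4M+2s$ nonzero points. Its exponents lie in $[-2M,2M+2s]$, so it holds identically.

**Step 3: units of the function field.** Consider the smooth projective curve with function field $\mathbb Q\big(y,\sqrt{D(x_{k_2}y^s)}\big)$. It has two conjugate points above $y=0$ and two above $y=\infty$.

The function $\tilde\theta=\frac12(\tilde t+\tilde w/\sqrt D)$ has norm 1 and trace $\tilde t\in\mathbb Q[y^{\pm1}]$. So its divisor is supported on these four points, and its orders at conjugate points are opposite. Define $\tilde\eta,\tilde\xi_1,\tilde\xi_2$ by the formulas of §2, with $C$ replaced by $C_0x_{k_2}y^s$. The divisors of $\tilde\xi_1$ and $\tilde\xi_2$ have the same two properties.

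At the point above $0$ where $\tilde\eta=-1$, the orders of $(\tilde\xi_1,\tilde\xi_2)$ are $(0,s)$. At the pole of $\tilde\eta$ they are $(-2s,-s)$. These two functions therefore generate every pair of orders in $2s\mathbb Z^2$. So for some integers $i,j$, the function $\tilde\theta^{2s}\tilde\xi_1^{-i}\tilde\xi_2^{-j}$ has no zeros or poles. It is a constant of norm 1, and so equals $\pm1$.

Specializing at $(y_k,\sqrt{D_k})$ gives $\theta_k^{4s}\in\Gamma_0$. Since $\Gamma/\Gamma_0\cong\mathbb Z$, it follows that $\theta_k\in\Gamma_0$. This contradicts (7). ∎

**Proof of Theorem 1.** Sum the bound of Proposition 7 over the types and over $O(N/I)$ intervals covering $[N,2N)$. The number of bad $k$ is
$$\ll NA^{-17}\log N\ll N^{39/40}.$$
Summing over dyadic ranges gives the stated bound for the exceptional set. Lemma 4(iv) gives $d_k\to\infty$. ∎

## 6. The fields $\mathbb Q(\sqrt{m^2-8})$

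We need an elementary lemma on polynomial values.

**Lemma 8.** Let $L$ be large and $H=\lceil\exp(20(\log L)^2)\rceil$. Let $Q\in\mathbb Z[x]$ have degree $g$, with $1\le g\le L$. Let $M$ be a nonzero integer with at most $L^3$ prime factors. Then $Q(x)\mid M$ for only $O(H/L)$ integers $0\le x<H$.

*Proof.* We may assume that $Q$ is primitive. By Gauss's lemma, $v_p(Q(x))=\sum_\zeta v_p(x-\zeta)$. Here $\zeta$ runs, with multiplicity, over the integral roots of $Q$ in $\overline{\mathbb Q}_p$. For $a\ge1$ put
$$w_{p,a}(x)=g^{-1}\,\#\{\zeta:\ v_p(x-\zeta)>a-1\}.$$
Each condition $v_p(x-\zeta)>a-1$ defines at most one residue class modulo $p^a$. So $w_{p,a}$ takes values in $[0,1]$, has period $p^a$, has mean at most $p^{-a}$, and is supported on at most $g$ classes. It is nonincreasing in $a$, and $v_p(Q(x))\le g\sum_aw_{p,a}(x)$.

Discard the $x$ with $w_{p,a}(x)>0$ for some $p\mid M$ and $p^a>L^5$. Also discard those within $H/L^2$ of a complex root of $Q$. This removes $O(H/L)$ integers. Every remaining $x$ with $Q(x)\mid M$ satisfies
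$$f(x):=\sum_pf_p(x)\ge\log(H/L^2),\qquad\text{where } f_p=\sum_{a:\ p^a\le L^5}w_{p,a}\log p.$$

Let $\mathbb E$ denote the mean over a full period. The $f_p$ are independent, by the Chinese remainder theorem. They are bounded by $5\log L$, and $\mathbb Ef\le6\log L$. Hence $\mathbb Ef^{j+1}\le(6+5j)\log L\cdot\mathbb Ef^j$, and so $\mathbb Ef^r\le(6r\log L)^r$.

Take $r=\lceil\log L\rceil$. A product of $r$ of the $f_p$ is nonnegative and has period at most $L^{5r}\le H$. So the average of $f^r$ over $[0,H)$ is at most $2(6r\log L)^r$. Since $\log(H/L^2)\ge6er\log L$, Markov's inequality leaves at most $2He^{-r}\le2H/L$ values of $x$. ∎

**Proof of Theorem 2.** It suffices to treat $X\le m<2X$. Put $L=\log X$ and $A=\lceil c\sqrt L/\log L\rceil$, where $c>0$ is a small absolute constant. Let $H$ be as in Lemma 8. Call $m$ *bad* if $d=m^2-8$ is squarefree and $R\le AL^2$. We show that there are $O(AX/L)$ bad $m$.

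Let $m$ be bad. Then $m$ is odd, and $\eta=(m+\sqrt d)/2$ generates a split prime $\mathfrak p$ of norm 2. As $\alpha$ runs over the numbers $\eta^e\epsilon^j$, the vectors $(\log|\alpha/\alpha'|,e)$ form a lattice of covolume $2R$. By Minkowski's theorem, some such $\alpha$ satisfies
$$\theta:=\alpha/\alpha'\ne\pm1,\qquad|\log|\theta||\le L/10,\qquad0\le e\le20AL.$$
Let $\tau$ be the least multiple of $\lfloor L/10\rfloor$ with $\tau\ge e$. It takes $O(A)$ values. Since $|\alpha\alpha'|=2^e$, we have
$$|\alpha|,\ |\alpha'|\ge2^{\tau/2}X^{-1/10}.$$

Put $\ell=\lfloor L\rfloor$. Cover the odd $m\in[X,2X)$ by $O(X/H)$ progressions
$$m=m_0+2^\ell x,\qquad0\le x<H,$$
with $m_0\in[X,2X)$. Fix one progression and one value of $\tau$. It suffices to show that they account for $O(H/L)$ bad $m$.

**The auxiliary polynomials.** In $K_{\mathfrak p}$ we have $\eta=\phi(2^\ell x)$. Here $\phi\in\mathbb Z_2[[z]]$ is the root of $\phi^2-(m_0+z)\phi+2$ with even constant term. Let $n=c_3A^2$, where $c_3$ is a large absolute integer.

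There are $U,V\in\mathbb Z[x]$ of degree less than $n$, not both zero, with
$$U+V\phi(2^\ell x)\equiv0\pmod{2^\tau},$$
whose coefficients are bounded by $2^{\tau/2}X^{3/5}$ and $2^{\tau/2}X^{-2/5}$ respectively. Indeed, more than $2^{n\tau}X^{n/5}$ pairs have nonnegative coefficients within these bounds. There are at most $2^{\tau(n+\tau/\ell)}$ residues, and $\tau^2/\ell\ll A^2L$. So two pairs have the same residue, and we take their difference.

Choose $c$ so small that $nH^n\le X^{1/10}$. For bad $m$, the number $\beta=(U(x)+V(x)\eta)/\alpha$ is an algebraic integer. Both of its conjugates are at most $3X^{4/5}$ in absolute value. Since $\beta-\beta'\in\sqrt d\,\mathbb Z$, we get $\beta=\beta'$.

**Counting the solutions.** Now regard $m=m_0+2^\ell x$ as a polynomial in $x$, and let $\tilde\eta=(m+\sqrt{m^2-8})/2$. The polynomial $Q=U^2+mUV+2V^2$ is nonzero, because $m^2-8$ is not a square in $\mathbb Q(x)$. Discard its at most $2n$ zeros. For every other bad $m$, the equality $\beta=\beta'\neq0$ shows that $\theta$ is the value of
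$$\tilde\theta=\frac{U+V\tilde\eta}{U+V\tilde\eta'}.$$
This function has norm 1 and trace $t=(2U+mV)^2/Q-2$. Since $\theta=\pm\alpha^2/2^e$, we have $2^\tau t(x)\in\mathbb Z$ at these points.

Suppose that $t$ is a polynomial. Then $\tilde\theta^{\pm1}$ is integral over $\mathbb Q[x]$. Since $m=\tilde\eta+2/\tilde\eta$, it follows that $\tilde\theta$ is a unit of $\mathbb Q[\tilde\eta^{\pm1}]$, that is, a constant times some $\tilde\eta^j$. So $\theta^2=\theta/\theta'=(\eta/\eta')^j$. The bound $|\log|\theta||\le L/10$ forces $j=0$. This contradicts $\theta\ne\pm1$, so no bad $m$ remains in this case.

Otherwise write $2^\tau t=Q_1/Q_2$, where $Q_1,Q_2\in\mathbb Z[x]$ are coprime and $1\le\deg Q_2\le2n\le L$. By Gelfond's inequality for factors of polynomials, both have size $O(AL)$. Their resultant $M\ne0$ therefore satisfies $\log|M|\ll A^3L=o(L^3)$. If $2^\tau t(x)\in\mathbb Z$, then $Q_2(x)\mid M$. By Lemma 8, this happens for $O(H/L)$ values of $x$. ∎

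## 7. Proof of Corollary 3

(a) The $d_k$ are odd fundamental discriminants, so they are squarefree. The product of the complete quotients over one period of $\sqrt d$ is the fundamental unit of $\mathbb Z[\sqrt d]$. Each of these quotients is less than $2\sqrt d$. So $R\le T(d)\log(2\sqrt d)$, and Theorem 1 applies.

(b) The class number formula reads $h=\sqrt d\,L(1,\chi_d)/(2R)$. The number $m^2-8$ is squarefree for a positive proportion of all $m$ [Es]. Also, $L(1,\chi_d)\ll\log\log x$ for all but $O(x^{1/4})$ fundamental discriminants $d\le x$ [GS, Proposition 2.2]. Now apply Theorem 2.

(c) Suppose that all Dirichlet $L$-functions are zero-free in a fixed half-plane $\operatorname{Re}s>\sigma_0$ with $\sigma_0<1$. Littlewood's classical argument then gives $L(1,\chi_d)\ll\log\log d$ for every $d$. Now apply Theorem 1 and the class number formula. ∎
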